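# The Kirchberg–Phillips theorem for quantum symmetries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that amenable outer actions of a countable unitary tensor category on Kirchberg algebras are classified by equivariant KK-theory. This classifies all outer coactions of finite dimensional C\*-Hopf algebras on unital Kirchberg algebras, with no Rohlin assumption. It also gives an analogue, for Kirchberg algebras, of Popa's classification of amenable subfactors.

## 1. Introduction

Kodaka and Teruya [KT], extending Izumi [I1], showed that approximately unitarily equivalent Rohlin coactions of a finite dimensional C\*-Hopf algebra are conjugate. The Rohlin property is restrictive: no nontrivial finite group has a Rohlin action on $\mathcal O_\infty$. The underlying problem is to classify *all* outer quantum symmetries, as Popa [Po] did for amenable subfactors. We solve this problem for amenable actions on Kirchberg algebras, that is, on separable, nuclear, simple, purely infinite C\*-algebras.

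**Previous results.**

- Gabe and Szabó [GS] extended the Kirchberg–Phillips theorem [Ph, Rø] to group actions. In particular, amenable outer actions of a countable group $G$ on Kirchberg algebras are classified by $KK^G$. Izumi [I2] showed that their theorem covers faithful minimal compact group actions with Kirchberg fixed point algebra.
- Beyond groups, general classification theorems have needed a Rohlin property [KT, BSV, GPS] or an AF inductive limit structure [CHJ].
- Arano, Kitamura and Kubota [AKK] constructed $KK^{\mathcal C}$ for a tensor category $\mathcal C$, with the classification of inclusions in view. Elliott intertwining [GN] and stable uniqueness [GKN1] are known in this setting.
- Kitamura [Ki] realized all $KK^{\mathcal C}$-classes of separable nuclear algebras by outer actions on Kirchberg algebras. Girón Pacheco, Kitamura and Neagu [GKN2] introduced an amenability condition for actions, the *amplified quasicentral approximation property*, and proved the amenable version of this realization theorem. They mention upcoming work on outer actions on Kirchberg algebras, which I have not seen.

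I know of no earlier proof of the following theorem, even for fusion categories or finite quantum groups. We call an action *amenable* if it has the amplified quasicentral approximation property. This is automatic when the category is amenable, for example when it is a fusion category.

**Theorem A.** *Let $\mathcal C$ be a unitary tensor category with countably many simple objects. Let $\alpha,\beta$ be amenable outer actions of $\mathcal C$ on Kirchberg algebras $A,B$, and let $x\in KK^{\mathcal C}(A,B)$ be invertible.*

1. *$x$ is the class of an equivariant Morita equivalence.*
2. *If $A,B$ are both stable, or both unital with $x_*[1_A]=[1_B]$ in $K_0(B)$, then $x$ is the class of a cocycle conjugacy.*

No UCT is assumed. The theorem covers discrete quantum groups and anomalous group actions, and it recovers the discrete case of [GS].

**Corollary B.** *Let $\alpha,\beta$ be amenable outer actions of $\mathcal C$ on unital Kirchberg algebras. Then $\alpha$ is cocycle conjugate to $\alpha\otimes\mathrm{id}_{\mathcal O_\infty}$, and $\alpha\otimes \mathrm{id}_{\mathcal O_2}$ is cocycle conjugate to $\beta\otimes\mathrm{id}_{\mathcal O_2}$.*

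Let $A\subset M$ be an irreducible unital inclusion of Kirchberg algebras with finite Watatani index. Its *standard invariant* $(\mathcal C,Q)$ consists of the unitary tensor category of $A$–$A$ correspondences generated by $M$, and the algebra object $Q=M$.

**Corollary C.** *Let $A_i\subset M_i$ $(i=1,2)$ be two such inclusions whose categories are amenable, for example inclusions of finite depth. They are isomorphic if and only if their standard invariants can be unitarily identified so that some invertible element of $KK^{\mathcal C}(A_1,A_2)$ sends $[1]$ to $[1]$. The inclusion $A_i\otimes\mathcal O_2\subset M_i\otimes\mathcal O_2$ is determined by the standard invariant alone.*

Let $H$ be a finite dimensional C\*-Hopf algebra with dual $H^0$. A coaction $\rho:A\to A\otimes H$ is *outer* if $A'\cap(A\rtimes_\rho H^0)=\mathbb C$.

**Corollary D.** *Outer coactions of $H$ on unital Kirchberg algebras $A_1,A_2$ are conjugate if and only if some invertible element of $KK^H(A_1,A_2)$ sends $[A_1]\in K_0^H(A_1)$ to $[A_2]$. For every such coaction $\rho$, the coaction $\rho\otimes\mathrm{id}_{\mathcal O_2}$ has the Rohlin property and is independent of $\rho$ up to conjugacy.*

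The main new tool is Proposition 3.3: the identity map of an amenable outer action approximately factors through $\mathcal C$ by inner maps. This turns an arbitrary isometry between two representations into an approximate intertwiner. We then follow the existence and uniqueness scheme of [Ph, Ga, GS]. No stable uniqueness theorem is needed.

## 2. Preliminaries

### 2.1 Actions

We take $\mathcal C$ strict, with simple unit $1$ and countably many objects, and write $XY=X\otimes Y$. In Sections 2–4 the indices $s,t$ run over representatives of the simple objects. Fix standard solutions $R_s:1\to\bar ss$ and $\bar R_s:1\to s\bar s$ of the conjugate equations, with $R_s^*R_s=\bar R_s^*\bar R_s=d_s$.

An *action* on $A$ is a unitary tensor functor $X\mapsto\alpha_X$ into the nondegenerate $A$–$A$ correspondences. It is *outer* if it is full. For unital simple $A$, Frobenius reciprocity shows that this holds exactly when $\alpha_s$ has no nonzero $A$-central vector for $s\ne1$.

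Until the end of Section 6, algebras carrying actions are unital and separable. Hilbert modules are countably generated. Each $\alpha_X$ is finitely generated projective [KPW].

For a Hilbert $A$-module $E$ put $EX=E\otimes_A\alpha_X$. We suppress coherence unitaries. Operators $T\in\mathcal L(E,E')$ and morphisms $f\in\mathcal C(X,Y)$ give $T\otimes f:EX\to E'Y$, which is compact if $T$ is.

**Convention.** A module map is tensored on the right with an identity whenever a product requires it. Thus for $x\in\mathcal L(E'X,E'Y)$, the expression $T^*xT$ means $(T^*\otimes1_Y)x(T\otimes1_X)$.

We encode the action in the separable C\*-category
$$\mathcal A(X,Y)=\mathcal L(AX,AY),$$
and define $\mathcal B$ from $(B,\beta)$ in the same way. Then $\mathcal A(1,1)=A$ and $\mathcal A(1,Y)=\alpha_Y$. We identify $f\in\mathcal C(X,Y)$ with $1_A\otimes f$. Frobenius reciprocity gives a finite decomposition
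$$\bigoplus_s\mathcal C(sX,Y)\otimes\mathcal A(1,s)\cong\mathcal A(X,Y),\qquad h\otimes x\mapsto h(x\otimes1_X).\tag{1}$$
Let $\Delta$ be the projection onto the summand $s=1$, which is spanned by the elements $b\otimes f$ with $b\in A$ and $f\in\mathcal C(X,Y)$. By (1), $\Delta$ commutes with $\,\cdot\otimes1_Z$, and with left and right multiplication by $A$ and by $\mathcal C$.

For a nuclear C\*-algebra $D$, we write $\mathcal A\otimes D$ for the category of the action $\alpha\otimes\mathrm{id}_D$.

### 2.2 Representations

A *representation* of $\mathcal A$ on a Hilbert $B$-module $E$ is a family of linear maps $\pi:\mathcal A(X,Y)\to\mathcal L(EX,EY)$ with
$$\pi(ab)=\pi(a)\pi(b),\qquad\pi(a^*)=\pi(a)^*,\qquad\pi(a\otimes f)=\pi(a)\otimes f\quad(f\in\mathcal C).$$
These maps are contractive. We call $\pi$ *unital* if $\pi(1_A)=1_E$, and *finite* if $\pi(1_A)$ is compact. A *morphism* $\mathcal A\to\mathcal B$ is a representation on $E=B$.

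Representations are the $\mathcal C$-Hilbert bimodules of [AKK] in different notation. The coherent isometries $v_Y:\alpha_Y\otimes_AE\to EY$ used there are $v_Y(x\otimes y)=\pi(x)y$. Conversely, $\pi(a)=v_Y(a\otimes1_E)v_X^*$. In particular, isomorphisms $\mathcal A\to\mathcal B$ are the cocycle conjugacies.

For representations $\pi,\rho$ on $E,E'$ and $T\in\mathcal L(E,E')$, put $[T,a]=T\pi(a)-\rho(a)T$. We use two observations.

**(O1)** Suppose $\pi,\rho$ are unital and $T_n^*\rho(a)T_n\to\pi(a)$ for all $a$. Expanding $[T_n,a]^*[T_n,a]$ shows that $[T_n,a]\to0$. The same then holds for the isometries $T_n(T_n^*T_n)^{-1/2}$, which are defined for large $n$.

**(O2)** If $(e_n)$ is an approximate unit of $\mathcal K(E)$, then $(e_n\otimes1_X)$ is one of $\mathcal K(EX)$. So the usual convexity argument gives an increasing approximate unit with $[e_n,a]\to0$ for all $a\in\mathcal A$. Then also $[g(e_n),a]\to0$ for continuous $g$.

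### 2.3 Equivariant KK-theory

A *cycle* $(\pi_+,\pi_-,U)$ consists of representations on $E_\pm$ and an operator $U\in\mathcal L(E_+,E_-)$ such that
$$[U,a]\ \ (a\in\mathcal A),\qquad(U^*U-1)\pi_+(1),\qquad(UU^*-1)\pi_-(1)$$
are compact. By (1), it suffices to test $a\in\alpha_Y$.

The group $KK^{\mathcal C}(A,B)$ of [AKK] consists of cycles modulo homotopy. Two cycles are homotopic if they are unitarily isomorphic to the endpoint fibres of a cycle over $B\otimes C[0,1]$. By cutting down to supports and applying functional calculus, we may *normalize* a cycle so that $\pi_\pm$ are unital and $\|U\|\le1$.

A finite representation $\varphi$ has a class $[\varphi]=[\varphi,0,0]$. Under this assignment composition becomes the Kasparov product, and equivariant Morita equivalences are invertible [AKK].

### 2.4 Amenability

For $f\in\mathcal C(s,tY)$ put
$$f^\sharp=(d_t/d_s)^{1/2}(1_{\bar t}\otimes\bar R_s^*)(1_{\bar t}\otimes f^*\otimes1_{\bar s})(R_t\otimes1_{Y\bar s})\in\mathcal C(Y\bar s,\bar t).$$
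Sums $\sum_f$ run over an orthonormal basis of isometries in $\mathcal C(s,tY)$. The $(f^\sharp)^*$ then form such a basis of $\mathcal C(\bar t,Y\bar s)$. The regular half-braiding [NY] on $\bigoplus_s\bar ss$ has entries
$$\sigma_Y^{ts}=\sum_ff^\sharp\otimes f:\ Y\bar ss\to\bar ttY.$$

Amenability is Morita invariant [GKN2, Theorem C]. For unital $A$, we use only the following part of its definition [GKN2, Definition B].

**(Am)** Given $\varepsilon>0$ and finitely many elements $a\in\mathcal A(1,Y)$, for various simple $Y$, there are $\xi_s^k\in\mathcal A(1,\bar ss)$, $k\in\mathbb N$, almost all zero, such that for each given $a$
$$\Big\|\sum_{k,s,t}(\xi_t^{k*}\otimes1_Y)\,\sigma_Y^{ts}\,(a\otimes1_{\bar ss})\,\xi_s^k-a\Big\|<\varepsilon .$$

For a single $k$ and $\xi_s=\lambda_sd_s^{-1/2}R_s$ with $\lambda_s\ge0$, the sum equals
$$d_Y^{-1}\sum_{s,t}\lambda_s\lambda_t\dim\mathcal C(s,tY)\cdot a.$$
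Amenability of $\mathcal C$ [HI] provides finitely supported unit vectors $\lambda$ for which these scalars tend to $1$. So (Am) holds for every action of an amenable category. For a fusion category, $\lambda_s$ proportional to $d_s$ gives exactly $1$.

### 2.5 Nonequivariant facts

**(F1)** Full properly infinite projections with the same $K_0$-class are Murray–von Neumann equivalent. A simple purely infinite algebra has real rank zero. In it, every projection is subequivalent to every nonzero projection, and nonzero projections exhaust $K_0$. Its ultrapowers are simple and purely infinite. These results are due to Cuntz, Zhang and Kirchberg; see [Rø].

**(F2)** Two unital injective homomorphisms from a separable nuclear algebra to a unital Kirchberg algebra are asymptotically unitarily equivalent if they have the same KK-class (Kirchberg; see [Ga, Theorem B]). We need this only for the domains $\mathcal O_\infty$ and $C[0,1]$. Also, $\mathcal O_\infty\otimes\mathcal O_\infty\cong\mathcal O_\infty$.

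**(F3)** Let $\omega$ be a pure state on a unital Kirchberg algebra $A$. By excision and pure infiniteness, there are isometries $u_n\in A$ with $u_n^*bu_n\to\omega(b)1$ for all $b\in A$. By the matrix form of Glimm's lemma and Kadison transitivity, every unital completely positive map $A\to M_N$ is a pointwise limit of maps $b\mapsto(\omega(a_i^*ba_j))_{ij}$ with $a_j\in A$. See [BO, §§1.4, 1.7].

## 3. Factoring the identity through the category

In Sections 3–5, $\alpha$ is an amenable outer action on a unital Kirchberg algebra $A$.

The first lemma is a form of proper outerness, known from [I2, HM]. We give a short proof. The use of ultrapowers follows Izumi.

**Lemma 3.1.** *Given $\varepsilon>0$ and finitely many $x_i\in\mathcal A(1,s_i)$ with $s_i\neq1$, there is an isometry $v\in A$ with $\|v^*x_iv\|<\varepsilon$ for all $i$.*

*Proof.* By iteration it suffices to treat one $x\in\mathcal A(1,s)$. Suppose that the infimum of $\|v^*xv\|$ over isometries $v$ is positive, and rescale it to $1$. Choose $y_n=v_n^*xv_n$ with $\|y_n\|\to1$. Work in an ultrapower $\mathcal A_{\mathcal U}$. Any subsequence of $(y_n)$ defines an element $y\in\mathcal A_{\mathcal U}(1,s)$ with $\|v^*yv\|=\|y\|=1$ for all isometries $v\in A_{\mathcal U}$.

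*Such a $y$ commutes with $A_{\mathcal U}$.* Let $e\in A_{\mathcal U}$ be a projection and put $h=ey^*eye\le e$. For every isometry $v$ with $vv^*\le e$, we have $\|v^*hv\|\ge\|v^*yv\|^2=1$. If $h\ne e$, pure infiniteness gives such a $v$ with $v^*(e-h)v\geq\kappa1$ for some $\kappa>0$, a contradiction. So $h=e$, which forces $(1-e)ye=0$. Applying this also to $1-e$ gives $ey=ye$. Projections span a dense subspace of $A_{\mathcal U}$, so the claim follows.

*The space $Z$ of $A_{\mathcal U}$-central elements of $\mathcal A_{\mathcal U}(1,s)$ is finite dimensional.* It has the scalar inner product $z^*z'$, because $A_{\mathcal U}$ is simple. Let $z_1,\dots,z_m\in Z$ be orthonormal, so that $\sum z_iz_i^*\le1$. Put $w_i=(z_i^*\otimes1_{\bar s})\bar R_s$. The elements $w_i^*w_i$ are central, hence scalar, and their sum is at most $d_s$. Since $z_i^*=R_s^*(w_i\otimes1_s)$, each is at least $1/d_s$. Hence $m\le d_s^2$.

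If $(y_n)$ had a uniformly separated subsequence, its shifts would give an infinite, bounded, uniformly separated subset of $Z$. So $(y_n)$ has a convergent subsequence. Its limit is a central vector of norm one in $\alpha_s$, contradicting outerness. ∎

**Lemma 3.2.** *For finite $F\subset\mathcal A$ and $\varepsilon>0$ there are an object $W_0$, an element $c\in\mathcal A(W_0,1)$ and finitely many $g_k\in\mathcal A(1,W_0)$ such that*
$$\Big\|\sum_kg_k^*\,\Delta(c^*ac)\,g_k-a\Big\|<\varepsilon\qquad(a\in F).$$

*Proof.* The map $a\mapsto\sum_k g_k^*\Delta(c^*ac)g_k$ commutes with $\,\cdot\otimes1_X$ and with multiplication by $\mathcal C$. By (1), we may therefore assume that each $a\in F$ lies in some $\mathcal A(1,Y)$ with $Y$ simple.

Take $\xi_s^k$ from (Am). Since $A$ is properly infinite, there are isometries $j_s\in\mathcal A(\bar s,1)$. Put
$$c_s=d_s^{1/2}R_s^*(j_s^*\otimes1_s)\in\mathcal A(s,1),\qquad g_{k,s}=(j_s\otimes1_s)\xi_s^k\in\mathcal A(1,s).$$
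For $x\in\mathcal A(s,tY)$ we have
$$\Delta(x)=\sum_fb_f\otimes f,\qquad b_f=d_s^{-1}\bar R_s^*(f^*x\otimes1_{\bar s})\bar R_s .$$
Indeed, on the summand of (1) indexed by a simple object $s'$, the formula for $b_f$ factors through $\mathcal C(s',1)$. So it vanishes if $s'\ne1$. For $s'=1$ it is the expansion in an orthonormal basis.

The conjugate equations give
$$(c_s\otimes1_{\bar s})\bar R_s=d_s^{1/2}j_s^*,\qquad\bar R_s^*(f^*\otimes1_{\bar s})(c_t^*\otimes1_{Y\bar s})=d_s^{1/2}j_tf^\sharp .$$
For $x=c_t^*ac_s$ we thus get $b_f=j_tf^\sharp(a\otimes1_{\bar s})j_s^*$. Hence
$$g_{k,t}^*\,\Delta(c_t^*ac_s)\,g_{k,s}=(\xi_t^{k*}\otimes1_Y)\sigma_Y^{ts}(a\otimes1_{\bar ss})\xi_s^k .$$
Let $W_0$ be the direct sum of the finitely many $s$ that occur. Let $c$ be the row $(c_s)_s$ and $g_k$ the column $(g_{k,s})_s$. ∎

**Proposition 3.3 (factorization).** *For finite $F\subset\mathcal A$ and $\varepsilon>0$ there are an object $W$, elements $p\in\mathcal A(W,1)$ and $q\in\mathcal A(1,W)$, and morphisms $f_a\in\mathcal C(WX,WY)$ for $a\in F\cap\mathcal A(X,Y)$, such that*
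$$\|q^*f_aq-a\|<\varepsilon,\qquad\|q\|^2\,\|p^*ap-f_a\|<\varepsilon .$$

*Proof.* Fix a pure state $\omega$ on $A$ and put $\Omega=(\omega\otimes\mathrm{id})\Delta:\mathcal A(X,Y)\to\mathcal C(X,Y)$. We need two approximations.

(i) *On any finite subset of $\mathcal A$, the map $\Omega$ is approximated by maps $x\mapsto u^*xu$ with $u\in A$ an isometry.* By (1), it suffices to consider $x\in\mathcal A(1,s)$. Choose an isometry $u_0$ by (F3) to handle the elements with $s=1$. For the others, apply Lemma 3.1 to the elements $u_0^*xu_0$ to get $v$. Then $u=u_0v$ works.

(ii) *The map $\mathrm{id}_A$ is a point-norm limit of maps*
$$b\mapsto\sum_{l,i,j=1}^Nr_{li}^*\,\omega(a_i^*ba_j)\,r_{lj},\qquad a_j,r_{lj}\in A .$$
By nuclearity, $\mathrm{id}_A$ approximately factors through unital completely positive maps $A\to M_N\to A$. Approximate the first map by (F3). Take $(r_{lj})$ to be the square root of the Choi matrix of the second.

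Now take $W_0,c,g_k$ from Lemma 3.2. Apply (ii) to the finitely many $A$-coefficients of the elements $\Delta(c^*ac)$, $a\in F$. With a good enough approximation, each $a\in F$ is at distance less than $\varepsilon$ from
$$\sum_{k,l,i,j}(r_{li}g_k)^*\,\Omega\big((ca_i)^*a(ca_j)\big)\,(r_{lj}g_k).\tag{2}$$
Let $W=W_0^{\oplus N}$. Let $p_0\in\mathcal A(W,1)$ be the row $(ca_j)_j$, and let $q_{kl}\in\mathcal A(1,W)$ be the column $(r_{lj}g_k)_j$. Put $f_a=\Omega(p_0^*ap_0)$. Then (2) equals $\sum_{k,l}q_{kl}^*f_aq_{kl}$.

Choose isometries $v_{kl}\in A$ with orthogonal ranges and put $q=\sum v_{kl}q_{kl}$. Since $A$ commutes with $\mathcal C$, the sum (2) equals $q^*f_aq$.

Finally, with $q$ now fixed, use (i) to choose $u$ such that $p=p_0u$ satisfies the second inequality. ∎

Let $\pi,\rho$ be unital representations on modules $E,E'$ over any algebra with a $\mathcal C$-action. For a contraction $T\in\mathcal L(E,E')$ put
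$$\eta(T)=\rho(p)(T\otimes1_W)\pi(q)\in\mathcal L(E,E').$$
Since $\rho(f_a)=1\otimes f_a$, any two contractions $T,T'$ satisfy
$$\big\|\eta(T')^*\rho(a)\eta(T)-\pi(q)^*(T'^*T\otimes f_a)\pi(q)\big\|<\varepsilon\qquad(a\in F).\tag{3}$$
If $T$ is an isometry, it follows that $\|\eta(T)^*\rho(a)\eta(T)-\pi(a)\|<2\varepsilon$. Together with (O1), this proves the following.

**Corollary 3.4.** *If $\pi,\rho$ are unital and $\mathcal L(E,E')$ contains an isometry, then it contains isometries $V_n$ with $[V_n,a]\to0$ for all $a\in\mathcal A$.*

## 4. Absorption of $\mathcal O_\infty$ and an embedding theorem

**Proposition 4.1.** $\mathcal A\cong\mathcal A\otimes\mathcal O_\infty$.

*Proof.* Apply Corollary 3.4 to $\mathrm{id}^{\oplus n}$ and $\mathrm{id}$. This gives $n$ isometries in $A$ with orthogonal ranges that almost commute with any given finite subset of $\mathcal A$. Hence there is a unital homomorphism $\gamma:\mathcal O_\infty\to\ell^\infty(A)/c_0(A)$ whose image commutes with $\mathcal A$.

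The rest is the standard argument of [Rø, §7.2]; see [EGJ] for tensor categories. By (F2), the C\*-algebra generated by $\gamma(\mathcal O_\infty)\otimes1$ and $1\otimes\mathcal O_\infty$ contains unitaries that approximately conjugate $1\otimes z$ to $\gamma(z)\otimes1$. They commute with $\mathcal A\otimes1$. Lifting them gives unitaries $w\in A\otimes\mathcal O_\infty$ for which
$$\|[w,a\otimes1]\|\quad\text{and}\quad\operatorname{dist}(w^*bw,\mathcal A\otimes1)$$
are arbitrarily small, for finitely many given $a\in\mathcal A$ and $b\in\mathcal A\otimes\mathcal O_\infty$.

Take dense sequences $(a_i)$ in $\mathcal A$ and $(b_i)$ in $\mathcal A\otimes\mathcal O_\infty$. Inductively choose unitaries $w_n$ and elements $a_{i,n}\in\mathcal A$, $i\le n$, with
$$\|\operatorname{Ad}(w_n^*\cdots w_1^*)(b_i)-a_{i,n}\otimes1\|<2^{-n}.$$
We also require $w_n$ to commute within $2^{-n}$ with $a_i\otimes1$ for $i\le n$, and with $a_{i,m}\otimes1$ for $i\le m<n$. Then $a\mapsto\lim_n\operatorname{Ad}(w_1\cdots w_n)(a\otimes1)$ is an isometric morphism. It sends $a_{i,n}$ to within $2^{1-n}$ of $b_i$, so it is onto. ∎

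For the rest of Sections 4 and 5, let $\beta$ be any action on a unital Kirchberg algebra $B$ with $\mathcal B\cong\mathcal B\otimes\mathcal O_\infty$. By (F2), there is a unital morphism
$$\mu:\mathcal B\otimes\mathcal O_\infty\to\mathcal B$$
such that $\mu(\,\cdot\otimes1)$ is asymptotically unitarily equivalent to $\mathrm{id}_{\mathcal B}$.

We identify a finite representation $\varphi$ with its unital restriction to the support $E_\varphi=\varphi(1)E$. By (F1), $E_\varphi\cong eB$ for a projection $e\in B$. So we may also view $\varphi$ as a morphism $\mathcal A\to\mathcal B$.

**Theorem 4.2.** *There is a nonzero finite representation of $\mathcal A$ over $B$.*

*Proof.* **Step 1: some nonzero representation exists.** Represent $A$ unitally on a separable Hilbert space $\mathcal H\neq0$, and put $\mathcal H_X=\alpha_X\otimes_A\mathcal H$. Elements of $\mathcal A(X,Y)$ act as operators $\mathcal H_X\to\mathcal H_Y$. Define Hilbert $B$-modules
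$$E^Y=\bigoplus_s\mathcal H_{Y\bar s}\otimes_{\mathbb C}\beta_s,\qquad E=E^1 .$$
The entries $\sum_ff^\sharp\otimes f$ define a unitary
$$U_Y:E^Y\to EY=\bigoplus_t\mathcal H_{\bar t}\otimes\beta_{tY},$$
because both sides decompose as $\bigoplus_{s,t,f}\mathcal H_{\bar t}\otimes\beta_s$. For $a\in\mathcal A(X,Y)$ put
$$\pi(a)=U_Y\Big(\bigoplus_s(a\otimes1_{\bar s})\otimes1\Big)U_X^*.$$
This is a unital $*$-functor.

For $g\in\mathcal C$, the identity $((1_t\otimes g^*)f)^\sharp=f^\sharp(g\otimes1_{\bar s})$ gives $\pi(g)=1_E\otimes g$. The identity $((f'\otimes1_Z)f)^\sharp=f'^\sharp(1_Y\otimes f^\sharp)$ gives $U_{YZ}=(U_Y\otimes1_Z)U_{Y,Z}$, where $U_{Y,Z}:E^{YZ}\to E^YZ$ has entries $\sum_f(1_Y\otimes f^\sharp)\otimes f$. These entries intertwine the action of $a$, so $\pi(a\otimes1_Z)=\pi(a)\otimes1_Z$. Thus $\pi$ is a unital representation on $E\neq0$.

**Step 2: there are nonzero projections $P_n\in\mathcal K(E)$ with $[P_n,a]\to0$ for all $a$.** We adapt the scaling element trick of Blackadar and Cuntz [BC].

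Fix a finite set $F\ni1_A$ and a small $\varepsilon>0$. Take $p,q,f_a$ from Proposition 3.3 and define $\eta$ with $\rho=\pi$. The algebra $\mathcal K(E)$ is simple and purely infinite. Pick orthogonal nonzero projections $k_1,k_2$ in it, and form the compact operator $z=\pi(p)((k_1+k_2)\otimes1_W)$.

By (O2), there is a positive contraction $e\in\mathcal K(E)$ with $\|e\|>1/2$ such that, with $e'=(1-e^2)^{1/2}$, every $a\in F$ satisfies
$$\|e\pi(a)e+e'\pi(a)e'-\pi(a)\|<\varepsilon,\qquad\|q\|\big(\|e'\pi(a)z\|+\|z^*\pi(a)e'\|\big)<\varepsilon .$$
Next choose a projection $k\in\mathcal K(E)$ with $\|q\|\,\|f_a\|\,\|(1-k)\pi(q)e\|<\varepsilon$ for $a\in F$. Choose $T_i\in\mathcal K(E)$ with $T_i^*T_i=k$ and $T_iT_i^*\le k_i$. Put
$$x_i=\eta(T_i)e=zT_i\pi(q)e.$$
By (3) and these choices, for $a\in F$,
$$\|x_i^*\pi(a)x_j-\delta_{ij}\,e\pi(a)e\|<3\varepsilon,\qquad\|e'\pi(a)x_i\|+\|x_i^*\pi(a)e'\|<\varepsilon .$$
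Hence $w=x_1+e'\in1+\mathcal K(E)$ satisfies
$$\|w^*\pi(a)w-\pi(a)\|<5\varepsilon,\qquad\|w^*x_2\|<4\varepsilon,\qquad\|x_2\|^2>\tfrac14-3\varepsilon .$$
For small $\varepsilon$, the operator $v=w(w^*w)^{-1/2}$ is therefore a nonunitary isometry in $1+\mathcal K(E)$. Let $F$ increase and $\varepsilon\to0$. By (O1), the projections $1-vv^*$ form the required sequence.

**Step 3: passing to a limit.** The maps $P_n\pi(\cdot)P_n$ are contractive and satisfy the axioms of a representation, except that they are only asymptotically multiplicative. View them as maps into $\mathcal B$.

Choose a nonzero projection $r\in\mathcal O_\infty$ with $[r]=0$, so that $\mathcal O_2$ embeds unitally in $r\mathcal O_\infty r$. Put
$$\varphi_n(a)=\mu(P_n\pi(a)P_n\otimes r).$$
On its nonzero support $E_n$, the map $\varphi_n$ commutes with a unital copy of $\mathcal O_2$.

*Claim.* For any sequences $m_i,n_i\to\infty$ there are, for large $i$, unitaries $V_i:E_{m_i}\to E_{n_i}$ with $\|V_i\varphi_{m_i}(a)V_i^*-\varphi_{n_i}(a)\|\to0$ for all $a$.

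Let $\mathcal R$ be the C\*-algebra of bounded sequences in $\mathcal L(E_{m_i}\oplus E_{n_i})$ that asymptotically commute with every $(\varphi_{m_i}\oplus\varphi_{n_i})(a)$, modulo null sequences. The two coordinate projections in $\mathcal R$ have unital copies of $\mathcal O_2$ in their corners. So they are properly infinite and have $K_0$-class zero.

By (F1), there are isometries between $E_{m_i}$ and $E_{n_i}$ in both directions. For fixed $p,q$, the estimate (3) holds for $\varphi_{m_i},\varphi_{n_i}$ up to an error tending to zero. A diagonal argument and the expansion in (O1) then show that each coordinate projection is subequivalent to the other in $\mathcal R$. So both are full, and they are equivalent by (F1). Lifting the equivalence and taking polar parts proves the claim.

Consequently, for every finite $F$ and $\varepsilon>0$, all $\varphi_n$ with $n$ large are unitarily equivalent within $\varepsilon$ on $F$. After passing to a subsequence and conjugating successively, we obtain a pointwise Cauchy sequence of unital maps on a fixed $E_n$. Its limit is a nonzero finite representation. ∎

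## 5. Classification of morphisms

From now on $t$ is a real parameter. For finite representations, write $\varphi\sim\psi$ if there is a norm-continuous path of unitaries $u_t:E_\varphi\to E_\psi$, $t\ge0$, with $[u_t,a]\to0$ for all $a$.

Asymptotically unitarily equivalent morphisms are equivalent in this sense: cut the unitaries down to the supports and take polar parts. In particular,
$$\varphi\sim\varphi':=\mu(\varphi(\cdot)\otimes1).$$
The representation $\varphi'$ commutes with a sequence of isometries $S_1,S_2,\dots$ of its support that have orthogonal ranges.

**Theorem 5.1.** *The map $\varphi\mapsto[\varphi]$ is a bijection from the nonzero finite representations of $\mathcal A$ over $B$, modulo $\sim$, onto $KK^{\mathcal C}(A,B)$.*

The map is well defined, since $\operatorname{Ad}(u_t)\varphi$ extends to a homotopy over $[0,\infty]$. We need three lemmas and a construction.

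**Lemma 5.2.** *Let $\varphi,\psi,\chi$ be finite, with $\varphi,\psi\ne0$. If $\varphi\oplus\chi\sim\psi\oplus\chi$, then $\varphi\sim\psi$.*

*Proof.* Let $\pi$ be any finite representation. By (F1) and Corollary 3.4, there are isometries $V_n:E_\pi\to E_{\varphi'}$ with $[V_n,a]\to0$. Then
$$(n+1-t)^{1/2}S_nV_n+(t-n)^{1/2}S_{n+1}V_{n+1},\qquad t\in[n,n+1],$$
is a continuous path of isometries that asymptotically intertwines $\pi$ with $\varphi'$. Hence such paths exist into $\varphi$, and likewise into $\psi$.

Consider the C\*-algebra of bounded continuous paths that asymptotically commute with $\varphi\oplus\psi\oplus\chi$, modulo paths tending to zero. By the previous paragraph, the projections $\varphi(1)$ and $\psi(1)$ are full and properly infinite in it. By hypothesis they have the same $K_0$-class. They are equivalent by (F1). Lift the equivalence and take polar parts. ∎

The next lemma uses Kasparov's idea of reducing homotopy invariance to a statement about $C[0,1]$.

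**Lemma 5.3.** *If $\Phi:\mathcal A\to\mathcal B\otimes C[0,1]$ is a morphism, then $\Phi_0\oplus\chi\sim\Phi_1\oplus\chi$ for some finite $\chi$.*

*Proof.* Choose a unital embedding $\kappa:C[0,1]\to\mathcal O_\infty$. By (F2), the homotopic embeddings $\mathrm{ev}_0\oplus\kappa$ and $\mathrm{ev}_1\oplus\kappa$ into $M_2(\mathcal O_\infty)$ are asymptotically unitarily equivalent. Tensor them with $\mathrm{id}_{\mathcal B}$, precompose with $\Phi$, and apply $\mu$ entrywise. This gives $\Phi_0'\oplus\chi\sim\Phi_1'\oplus\chi$ for $\chi=\mu\circ(\mathrm{id}\otimes\kappa)\circ\Phi$. ∎

By Theorem 4.2, we may fix a unital finite representation $\theta_0$ on a module $P_0\ne0$ that commutes with isometries $S_i$ having orthogonal ranges. Put
$$P=P_0\oplus P_0,\qquad\theta=\theta_0\oplus0,\qquad L=P^{\oplus\infty},\qquad\Theta=\theta^{\oplus\infty},$$
and let $S_i$ act diagonally on $P$. Let $D$ be $B$ or $B\otimes C[0,1]$. In the second case the same letters denote the constant families.

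**Lemma 5.4.** *For every representation $\pi$ on a Hilbert $D$-module $E$, there is a unitary $\Lambda:E\oplus L\to L$ such that $\operatorname{Ad}\Lambda(\pi\oplus\Theta)(a)-\Theta(a)$ is compact for all $a$.*

*Proof.* We follow Arveson's proof of Voiculescu's theorem. We first find an isometry $V\in\mathcal L(E,L)$ with every $[V,a]$ compact.

By Kasparov's stabilization theorem, every Hilbert $D$-module is a direct summand of $P_0^{\oplus\infty}$. Embed $(1-\pi(1))E$ in the zero summand of $\Theta$. It remains to treat unital $\pi$, with target $\theta_0^{\oplus\infty}$.

Corollary 3.4 gives isometries $V_n:E\to P_0^{\oplus\infty}$. By (O2), taking square roots of successive differences along a subsequence, we get positive $e_n\in\mathcal K(E)$ with $\sum e_n^2=1$ strictly. We can choose both sequences so that
$$\sum_n\big(\|[V_n,a]\|+\|[e_n,a]\|\big)<\infty$$
for $a$ in a dense set. Then $Vy=(V_ne_ny)_n$ defines an adjointable isometry into $(P_0^{\oplus\infty})^{\oplus\infty}\cong P_0^{\oplus\infty}$. For $a$ in the dense set, $[V,a]$ is a norm-convergent sum of compact operators. So it is compact for all $a$.

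Now take such a $V$ for $\pi^{\oplus\infty}$, and identify $E\oplus E^{\oplus\infty}$ with $E^{\oplus\infty}$. The unitary
$$\Lambda(y,z)=V(y,V^*z)+(1-VV^*)z$$
has the required property. ∎

### Compression

The following construction is a closed form of the unitary path argument in Gabe's existence theorem [Ga]. Define
$$J:L\to P,\quad J(y_i)=\sum_iS_iy_i,$$
$$j:\mathcal K(LX,LY)\to\mathcal L(PX,PY),\quad j(k)=\sum_{i,l}S_ik_{il}S_l^*.$$
The map $J$ preserves inner products but need not be adjointable. The map $j$ is defined on finite matrices and extended by continuity. It preserves products, adjoints and $\,\cdot\otimes f$. It also satisfies $j(\Theta(a)k)=\theta(a)j(k)$ and $j(k)J=Jk$.

Suppose $\rho$ is a representation on $L$ with $\rho(a)-\Theta(a)$ compact for all $a$. These identities show that
$$\rho^\flat(a)=\theta(a)+j(\rho(a)-\Theta(a))$$
is a representation on $P$, hence a finite one. They also give
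$$\rho^\flat(a)J=J\rho(a),\qquad\rho^\flat(a)j(k)=j(\rho(a)k).\tag{4}$$

Now let $(\pi_+,\pi_-,U)$ be a normalized cycle over $D$. Put $E=E_-\oplus E_+$ and form the unitary
$$\tilde U=\begin{pmatrix}U&(1-UU^*)^{1/2}\\-(1-U^*U)^{1/2}&U^*\end{pmatrix}:E_+\oplus E_-\to E .$$
The representations $\lambda_+=\operatorname{Ad}\tilde U(\pi_+\oplus0)$ and $\lambda_-=\pi_-\oplus0$ on $E$ agree modulo compacts. Take $\Lambda$ from Lemma 5.4 for $\lambda_-$, and put
$$\rho_\pm=\operatorname{Ad}\Lambda(\lambda_\pm\oplus\Theta).\tag{5}$$
Both agree with $\Theta$ modulo compacts, so $\rho_\pm^\flat$ are defined. Cut down to its supports, the cycle $(\rho_+,\rho_-,1)$ is isomorphic to the original cycle plus a degenerate one. So it has the same class.

### Proof of Theorem 5.1

**Surjectivity.** Let $x\in KK^{\mathcal C}(A,B)$, and write $x=[\rho_+,\rho_-,1]$ as in (5). Consider the Hilbert $B\otimes C[0,1]$-module
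$$\mathcal E=\{y\in C([0,1],P):y(0)\in JL\}.$$
The module $\mathcal EX$ has the same description with $PX$ and $LX$ in place of $P$ and $L$. By (4), the representations $\rho_\pm^\flat$ act pointwise on $\mathcal E$.

Their difference $j(\rho_+(a)-\rho_-(a))$ is compact there. Indeed, it is a norm limit of operators supported on the finitely generated summands $C([0,1],\sum_{i\le n}S_iP)$ of $\mathcal E$. So we have a homotopy of cycles, and its two fibres give
$$x=[\rho_+^\flat,\rho_-^\flat,1]=[\rho_+^\flat\oplus\theta]-[\rho_-^\flat\oplus\theta].$$

It remains to represent negatives. For a nonzero finite $\chi$, let $\chi^-$ be the restriction of $\chi'$ to the range of $1-S_1S_1^*-S_2S_2^*$, using the isometries that commute with $\chi'$. Then $\chi'\cong\chi'\oplus\chi'\oplus\chi^-$, so $[\chi^-]=-[\chi]$. Hence $x$ is the class of the nonzero finite representation $\rho_+^\flat\oplus\theta\oplus(\rho_-^\flat\oplus\theta)^-$.

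**Injectivity.** Suppose $[\varphi]=[\psi]$. Then there is a normalized cycle over $B\otimes C[0,1]$ whose fibre at $0$ is $(\varphi,\psi,0)$ and whose fibre at $1$ is the zero module. Apply (5) to it. The representations $\rho^\flat_\pm$ may be viewed as morphisms $\mathcal A\to\mathcal B\otimes C[0,1]$.

At $t=1$ the module $E$ vanishes, so $\rho^\flat_{+,1}=\rho^\flat_{-,1}$.

At $t=0$ the module $E$ is $E_\psi\oplus E_\varphi$. So the projection $k=\Lambda_0(1\oplus0)\Lambda_0^*$ is compact. It commutes with $\rho_{\pm,0}$. These two representations agree on $(1-k)L$, and on $kL$ they are isomorphic to $\varphi\oplus0$ and $\psi\oplus0$ respectively.

By (4), the projection $j(k)$ commutes with $\rho_{\pm,0}^\flat$, and these agree on its complement. Moreover, $J$ identifies $kL$ with $j(k)P$. Hence, for one finite representation $\chi$,
$$\rho^\flat_{+,0}\cong\varphi\oplus\chi,\qquad\rho^\flat_{-,0}\cong\psi\oplus\chi .$$
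Applying Lemma 5.3 to $\rho_+^\flat$ and to $\rho_-^\flat$ gives $\varphi\oplus\tilde\chi\sim\psi\oplus\tilde\chi$ for some finite $\tilde\chi$. Lemma 5.2 now gives $\varphi\sim\psi$. ∎

## 6. Proof of Theorem A

**The unital case.** Assume that $A,B$ are unital and $x_*[1_A]=[1_B]$. By Proposition 4.1, Theorem 5.1 applies with either action as source or target.

Choose a nonzero finite $\varphi$ with $[\varphi]=x$. Its support has $K_0$-class $[1_B]$, so it is isomorphic to $B$ by (F1). Thus we may take $\varphi:\mathcal A\to\mathcal B$ to be a unital morphism. Likewise $x^{-1}=[\psi]$ for a unital morphism $\psi$. Theorem 5.1 gives $\psi\varphi\sim\mathrm{id}$ and $\varphi\psi\sim\mathrm{id}$.

We finish with an Elliott intertwining that keeps track of paths, as in [Ph]. Put $\varphi_1=\varphi$. Alternately choose unitary conjugates $\psi_n$ of $\psi$ and $\varphi_{n+1}$ of $\varphi$, with unitary paths $u^n_t\in A$ and $v^n_t\in B$ starting at $1$. Along the way choose increasing finite sets $F_n\subset\mathcal A$ and $G_n\subset\mathcal B$ with dense unions. We require:

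- $\varphi_n(F_n)\subset G_n$ and $\psi_n(G_n)\subset F_{n+1}$;
- $\operatorname{Ad}(u^n_t)\psi_n\varphi_n\to\mathrm{id}$ as $t\to\infty$, with error less than $2^{-n}$ on $F_n$ for all $t\geq0$;
- $\operatorname{Ad}(v^n_t)\varphi_{n+1}\psi_n\to\mathrm{id}$ as $t\to\infty$, with error less than $2^{-n}$ on $G_n$ for all $t\geq0$.

To achieve this, start each path at a late time and absorb its initial value into the new morphism.

Put $z^n_t=\varphi_{n+1}(u^n_t)(v^n_t)^*$. Then $\operatorname{Ad}(z^n_t)\varphi_n\to\varphi_{n+1}$ pointwise, and
$$\|\operatorname{Ad}(z^n_t)\varphi_n(a)-\varphi_{n+1}(a)\|<2^{1-n}\qquad(a\in F_n,\ t\ge0).\tag{6}$$
Taking $t=0$ shows that $\varphi_n$ converges pointwise to a morphism $\Phi$. Similarly $\psi_n$ converges, and its limit is inverse to $\Phi$.

Choose $0=t_1<t_2<\cdots\to\infty$ inductively so that
$$Z^n_t=z^n_{(t-t_n)_+}\cdots z^1_{(t-t_1)_+}$$
satisfies $\|\operatorname{Ad}(Z^n_t)\varphi(a)-\varphi_{n+1}(a)\|<2^{-n}$ for $a\in F_{n+1}$ and $t\ge t_{n+1}$. Put $Z_t=Z^n_t$ on $[t_n,t_{n+1}]$. This path is continuous. By (6), for $n\geq2$ and $t$ in that interval, $\operatorname{Ad}(Z_t)\varphi$ is within $2^{2-n}$ of $\varphi_{n+1}$ on $F_n$.

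Hence $\varphi\sim\Phi$. So $\Phi$ is a cocycle conjugacy with $[\Phi]=x$.

**The general case.** Actions transport along Morita equivalences, and outerness and amenability are preserved. Replace $A$ by a nonzero unital corner. Then replace $B$ by $eBe$, where $e\ne0$ is a projection of class $x_*[1_A]$. The unital case now gives part 1.

Between stable separable algebras, every imprimitivity bimodule comes from an isomorphism, by the Brown–Green–Rieffel theorem. This gives the stable case of part 2. ∎

## 7. Proofs of the corollaries

**Corollary B.** The first statement is Proposition 4.1.

The action $\alpha\otimes\mathrm{id}_{\mathcal O_2}$ is outer, because slices of central vectors are central. It is amenable, as one sees by tensoring the approximating vectors with $1$. The generators of $\mathcal O_2$ give an isomorphism of representations $\mathrm{id}\cong\mathrm{id}\oplus\mathrm{id}$. So $A\otimes\mathcal O_2$ is a zero object of $KK^{\mathcal C}$. The same holds for $B\otimes\mathcal O_2$. Apply Theorem A to $x=0$. ∎

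**Corollary C.** An isomorphism of inclusions preserves the unique conditional expectation, and therefore transports all the data.

Conversely, the tautological actions of $\mathcal C$ on $A_i$ are outer and amenable. So Theorem A gives an isomorphism $\Phi:\mathcal A_1\to\mathcal A_2$. Let $m:QQ\to Q$ and $\iota:1\to Q$ be the multiplication and the unit. Then $M_i=\mathcal A_i(1,Q)$, with product
$$x\cdot y=m(x\otimes1_Q)y,$$
and $A_i$ is embedded by $b\mapsto\iota b$.

Thus $\Phi$ restricts to an algebra isomorphism $M_1\to M_2$ that carries $A_1$ onto $A_2$ and respects the $A_i$-valued inner products. It preserves the involution, since left multiplication by $x^*$ is the adjoint of left multiplication by $x$. The same argument applied to Corollary B gives the last statement. ∎

**Corollary D.** Let $\mathcal C$ be the category of finite dimensional unital $*$-representations $(X,V_X)$ of $H$, with the tensor product reversed. It is a fusion category. A coaction $\rho$ on $A$ gives the action $\alpha_X=A\otimes V_X$, with left multiplication through $(\mathrm{id}\otimes X)\rho$.

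For two such actions, coherent unitaries $E\otimes V_X\to EX$ amount to a compatible coaction on $E$. So our representations are the equivariant correspondences, and $KK^{\mathcal C}$ is the Baaj–Skandalis group $KK^H$; see [AKK].

Let $V\in(A\rtimes H^0)\otimes H$ be the canonical unitary, which satisfies $(a\otimes1)V^*=V^*\rho(a)$. The rows of the matrices $(\mathrm{id}\otimes X)(V^*)$ give a decomposition of $A$-bimodules
$$A\rtimes H^0\cong\bigoplus_{X\text{ irreducible}}\alpha_X^{\oplus\dim X}.$$
Hence the two meanings of outerness agree.

For outer $\rho$, the crossed product is simple and purely infinite. To see this, let $\mathsf E$ be the faithful expectation onto $A$, and let $y\ge0$ be a nonzero element of the crossed product. Choose $b\in A$ with $\mathsf E(b^*yb)=1$. Lemma 3.1 gives an isometry $v\in A$ with $\|v^*b^*ybv-1\|<1$, which proves the assertion.

Now let $\rho_1,\rho_2$ be outer, and let $x$ be an equivalence as in the statement. It preserves the unit class in $K_0$. So Theorem A realizes it by an isomorphism $\theta:A_1\to A_2$ and a $\rho_2$-cocycle $u$ with
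$$(\theta\otimes\mathrm{id})\rho_1=\operatorname{Ad}(u)\rho_2\theta .$$
The equivariant module $(A_2,u\rho_2)$ represents $x_*[A_1]$. By hypothesis, it has the same class as $(A_2,\rho_2)$ in $K_0^H(A_2)=K_0(A_2\rtimes H^0)$.

By the Green–Julg correspondence and (F1), these two nonzero equivariant modules are unitarily isomorphic. Hence $u=(w\otimes1)\rho_2(w^*)$ for a unitary $w\in A_2$, and $\operatorname{Ad}(w^*)\theta$ is a conjugacy. The converse is clear.

Since the coactions $\rho\otimes\mathrm{id}_{\mathcal O_2}$ are zero objects of $KK^H$, they are all conjugate. It remains to find one with the Rohlin property. Tensor the UHF model of [KT, §7] with $\mathrm{id}_{\mathcal O_2}$. By [KT, Corollary 6.4], this is a Rohlin coaction on a Kirchberg algebra $A$.

We check that it is outer. By [KT, Lemmas 5.3 and 5.6], there is a nonzero projection $p$ in the central sequence algebra of $A$ with $pyp=\mathsf E(y)p$ for all $y\in A\rtimes H^0$. Suppose $y$ commutes with $A$ and $\mathsf E(y)=0$. Then $yp=0$, so $\mathsf E(y^*y)p=0$. Since $\mathsf E(y^*y)$ is a scalar, $y=0$. ∎
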